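\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\Hb}{\overline{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\title[A correlation threshold for nonconvex homogenization]{A sharp correlation threshold for the homogenization of nonconvex Hamilton-Jacobi equations}
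\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider first-order Hamilton-Jacobi equations on $\R^d$, $d\ge2$, with a coercive random Hamiltonian of arbitrary shape, and ask how much decorrelation is needed for homogenization. For Gaussian media with covariances bounded by $\kappa(|x|)$ and $d\ge3$, the answer is an integral test: all such equations homogenize if and only if $\int^\infty\sqrt{\kappa(e^{y^2})}\,dy<\infty$. The test is also sufficient when $d=2$. We further prove homogenization under uniform strong mixing with no rate, which answers a question of Ziliotto, and under any power-law mixing between a ball and the exterior of its double. In each case the effective Hamiltonian is given by the variational formula known from first-passage percolation, and by its dual.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

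\section{Introduction}
\subsection{Overview}
In first-passage percolation, a single traveller crosses a random medium as cheaply as possible. Krishnan~\cite{K} treats the law of large numbers for the passage time as a homogenization theorem. He writes the effective Hamiltonian, which is dual to the time constant, as an inf-sup over functions with stationary increments. No decay of correlations is needed, because the Hamiltonian is convex. We study the same limit and the same formula without convexity.

Let $d\ge2$, and let $\{V^z\}_{z\in\Z^d}$ be an ergodic group of measure-preserving maps of a probability space $(\Omega,\mathcal F,\Prob)$. A \emph{medium} is a measurable function $H\colon\R^d\times\R^d\times\Omega\to\R$ that is
\begin{enumerate}
\item stationary: $H(p,x+z,\w)=H(p,x,V^z\w)$ for $z\in\Z^d$;
\item bounded and Lipschitz in $(p,x)$ on $\{|p|\le K\}\times\R^d$, uniformly in $\w$, for each $K$;
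\item coercive: $\inf_{x,\w}H(p,x,\w)\to\infty$ as $|p|\to\infty$.
\end{enumerate}
For uniformly continuous $g$, let $u^\e$ be the viscosity solution of
\begin{equation}\label{eq:hj}
\partial_tu^\e+H(Du^\e,x/\e,\w)=0,\qquad u^\e(\cdot,0)=g.
\end{equation}
The medium \emph{homogenizes} if there is a deterministic continuous $\Hb$ such that almost surely, for every $g$, $u^\e$ converges locally uniformly to the solution of
\begin{equation}\label{eq:hjbar}
\partial_tu+\Hb(Du)=0,\qquad u(\cdot,0)=g.
\end{equation}
Ziliotto~\cite{Z} showed that some media do not homogenize. Our subject is the amount of decorrelation that rules this out for every Hamiltonian.

\subsection{Games as a Homogenization Problem}
A nonconvex Hamiltonian gives the traveller an opponent. If two players choose controls $v$ and $w$, the state moves with velocity $f(v,w)$, and the first player pays the second at rate $c(x,v,w,\w)$, then the value of the game solves a Hamilton-Jacobi equation with
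\[
H(p,x,\w)=\max_v\min_w\{-p\cdot f(v,w)-c(x,v,w,\w)\};
\]
see Evans and Souganidis~\cite{ES}. Homogenization is a law of large numbers for this value. The subadditive ergodic theorem no longer identifies the limit. Moreover, a player may be able to hold the state on a long, thin, atypical part of the medium, which ergodic averages do not see. If such parts favor the two players in turn as the scale grows, the value oscillates.

\subsection{Background on the Effective Hamiltonian}
Convex media homogenize by the theorems of Souganidis~\cite{S} and Rezakhanlou and Tarver~\cite{RT}. The variational formula in the continuum goes back to Lions and Souganidis~\cite{LS} and Kosygina, Rezakhanlou and Varadhan~\cite{KRV}. Ergodicity also suffices for level-set convex Hamiltonians~\cite{AS} and in one dimension~\cite{ATY,G}.

Feldman and Souganidis~\cite{FS} extended Ziliotto's counterexample to Hamiltonians with a strict saddle. There are viscous counterexamples as well~\cite{FFZ,J}. Ziliotto's medium is polynomially mixing between sets of bounded diameter. He closes his paper by asking whether homogenization holds when the strong mixing coefficient between arbitrary sets at distance $r$ tends to zero~\cite[\S3.2]{Z}.

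The closest published positive results combine independence at a finite distance with a restriction on $H$. Armstrong and Cardaliaguet~\cite{AC} assume positive homogeneity. Feldman and Souganidis~\cite{FS} assume star-shaped sublevel sets. Garnier and Ziliotto~\cite{GZ}, and Davini, Saona and Ziliotto~\cite{DSZ}, assume that the state always advances in a fixed direction.

\section{Main Results}
\subsection{Notation}
$B(x,r)$ is the closed Euclidean ball, $B_r=B(0,r)$, and $\ell_p(x)=p\cdot x$. The letter $C$ denotes a constant whose value can vary. For $D\subset\R^d$, $\mathcal F(D)$ is generated by $H(p,x,\cdot)$ with $p\in\R^d$, $x\in D$. The mixing coefficients are
\[
\alpha(D,D')=\sup_{E\in\mathcal F(D),\,E'\in\mathcal F(D')}|\Prob(E\cap E')-\Prob(E)\Prob(E')|,
\qquad
\alpha^*(r)=\sup_{\dist(D,D')\ge r}\alpha(D,D').
\]
The letter $\kappa$ always denotes a positive nonincreasing function.

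\subsection{Main Results}
\begin{define}[Gaussian medium]
A medium is \emph{Gaussian with envelope $\kappa$} if $\Omega=(\R^n)^{\Z^d}$ with its shifts, the coordinates $(\xi_z)$ form a centered stationary Gaussian field with $\|\E[\xi_0\xi_z^T]\|\le\kappa(|z|)$, and for some $R_0$ and every $K$,
\[
|H(p,x,\xi)-H(p,x,\xi')|\le C_K\max_{|z-x|\le R_0}|\xi_z-\xi'_z|\qquad\text{for }|p|\le K.
\]
\end{define}
The threshold is described by the condition
\begin{equation}\label{eq:test}
\int_1^\infty\sqrt{\kappa(e^{y^2})}\,dy<\infty .
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge2$. A medium homogenizes under any one of these conditions:
\begin{enumerate}
\item[(a)] it is Gaussian, with an envelope that satisfies \eqref{eq:test};
\item[(b)] $\alpha^*(r)\to0$ as $r\to\infty$;
\item[(c)] $\alpha(B_r,\R^d\setminus B_{2r})\le Cr^{-\beta}$ for some $\beta>0$.
\end{enumerate}
\end{theorem}

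Part (b) answers Ziliotto's question. Part (a) is optimal when $d\ge3$.

\begin{theorem}\label{thm:sharp}
Let $d\ge3$, and let $\kappa$ violate \eqref{eq:test}. There is a Gaussian medium with envelope $\kappa$ such that, for $g=0$, $u^\e(0,1)$ converges in probability to $1$ along one sequence $\e\to0$ and to $-1$ along another.
\end{theorem}

For instance, if $d\ge3$, covariances of order $(\log|z|)^{-\gamma}$ guarantee homogenization exactly when $\gamma>1$. Those of order $(\log|z|)^{-1}(\log\log|z|)^{-\gamma}$ do so exactly when $\gamma>2$.

Next we turn to the formula. Let $\mathcal S$ be the set of measurable $\phi(x,\w)$ that are Lipschitz in $x$ uniformly in $\w$, have $\Z^d$-stationary increments, and satisfy $\E[\phi(e_i)-\phi(0)]=0$ for each $i$. Let $\mathcal H^+(\phi,p,\w)$ be the least $\mu$ for which $H(p+D\phi,x,\w)\le\mu$ on $\R^d$ in the viscosity sense. Let $\mathcal H^-(\phi,p,\w)$ be the greatest $\mu$ for which the opposite inequality holds in the viscosity sense.

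\begin{cor}\label{cor:formula}
Under the hypotheses of Theorem~\ref{thm:main},
\[
\Hb(p)=\inf_{\phi\in\mathcal S}\esssup_\w\mathcal H^+(\phi,p,\w)=\sup_{\phi\in\mathcal S}\essinf_\w\mathcal H^-(\phi,p,\w).
\]
\end{cor}

\section{Discussion}
\subsection{The Three Hypotheses}
Condition (a) needs no white-noise representation, positive correlation or monotonicity. It includes the lattice Gaussian free field in $d\ge3$ and every field with power-law covariances. Condition (b) concerns arbitrary sets but has no rate. Condition (c) concerns sets whose size is comparable to their distance. This is the regime in which the long segments in~\cite{Z} create dependence.

\subsection{Related Techniques}
Flat and nonflat parts of $\Hb$ behave differently already in the convex error estimates of~\cite{ACS}, and our proof is organized around this distinction. We use renormalization with sprinkling in the manner of Sznitman~\cite{Sz}. The use of the Gaussian covariance identity for decoupling follows Muirhead~\cite{M}, who reaches logarithmic correlations in level-set percolation. The integral \eqref{eq:test} is the large-scale analogue of the one in Fernique's continuity criterion~\cite{F}. For (b) we use Bradley's comparison of mixing coefficients~\cite{B}. The principle that a straight path cannot avoid typical boxes is familiar from Aizenman and Burchard~\cite{AB}. The reduction to affine initial data is known; see~\cite{DK}. The game in Theorem~\ref{thm:sharp} is modelled on those of~\cite{Z,FS}, with nested Gaussian slabs in place of planted segments.

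\subsection{Other Problems}
We do not know whether \eqref{eq:test} is necessary when $d=2$: our example uses one direction for each player and a third for a drift. We do not treat viscous equations or rates of convergence, and we do not claim that the extrema in Corollary~\ref{cor:formula} are attained.

\section{Outline of Proof}
\subsection{Homogenization}\mbox{}

\noindent\textbf{Step 1. Decoupling.}
We first isolate what the three hypotheses have in common. A random variable $X$ is a \emph{$K$-observable of radius $r$} if
\[
|X(\w)-X(\w')|\le\sup_{|p|\le K,\ |x|\le r}|H(p,x,\w)-H(p,x,\w')|\qquad\forall\,\w,\w'.
\]
It is then $\mathcal F(B_r)$-measurable. Write $X_z=X\circ V^z$. Infima and order statistics of observables are observables. A set $Z\subset\Z^d$ is \emph{$r$-sparse} if its points are at least $4r$ apart.

\begin{prop}\label{prop:dec}
Under \textup{(a)}, \textup{(b)} or \textup{(c)}, the following hold for each $K$, uniformly over $K$-observables $X$ of radius $r$ and $r$-sparse sets $Z$.
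\begin{enumerate}
\item[(D1)] Given $m$ and $\e>0$, for large $r$ and $|Z|=m$,
\[
\Prob(X_z\le0\ \forall z\in Z)\le\Prob(X\le\e)^m+\e.
\]
\item[(D2)] Given $c>0$, there are $\theta>0$ and a function $\tilde\kappa$ satisfying \eqref{eq:test} such that, for large $N$, $r^\theta\ge N$ and $|Z|\le N^d$,
\[
\Prob\bigl(X\le\sqrt{\tilde\kappa(N)\log N}\bigr)\le N^{-3d}
\ \Longrightarrow\
\Prob\bigl(\#\{z\in Z:X_z\le0\}\ge N^c\bigr)\le N^{-3d-1}.
\]
\end{enumerate}
\end{prop}
Here $\tilde\kappa$ is again positive and nonincreasing. The rest of the proof applies to any medium that satisfies (D1) and (D2).

\medskip\noindent\textbf{Step 2. Four candidates for $\Hb$.}
Let $S_tg$ solve \eqref{eq:hj} with $\e=1$. This is a monotone semigroup that commutes with adding constants. We use the standard Lipschitz and domain-of-dependence estimates for coercive equations~\cite{BC}. For each $K$ there is $\Lambda=\Lambda(K)\ge\max(K,1)$, nondecreasing in $K$, such that for $K$-Lipschitz $g,g'$,
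\begin{gather}
|S_tg(x)-S_{t'}g(x')|\le\Lambda(|x-x'|+|t-t'|),\label{eq:lip}\\
S_tg(x)-S_tg'(x)\le\max_{B(x,\Lambda t)}(g-g'),\label{eq:comp}
\end{gather}
and $t^{-1}S_tg(0)$ is a $\Lambda$-observable of radius $\Lambda t$.

For a nonempty compact convex set $Q\subset\R^d$, put
\[
\psi_Q(x)=\min_{q\in Q}q\cdot x,\qquad h_t(Q,x)=-t^{-1}S_t[\psi_Q(\cdot-x)](x).
\]
We identify $p$ with $\{p\}$, so $h_t(p,x)=(p\cdot x-S_t\ell_p(x))/t$. Note that $h_t(Q,x)$ increases with $Q$. For $Q,Q'\subset B_K$ at Hausdorff distance $d_H(Q,Q')$,
\begin{equation}\label{eq:reg}
|h_t|\le\Lambda,\qquad |h_t(Q,x)-h_{t'}(Q',x')|\le C\Bigl(d_H(Q,Q')+\frac{|x-x'|+|t-t'|}{t}\Bigr).
\end{equation}
Call a function of $t$ \emph{negligible} if it is $O(t^{-\theta})$ for some $\theta>0$. Define
\begin{align*}
H_-(p)&=\sup\{\mu:\Prob(h_t(p,0)\le\mu)\to0\},& a(Q)&=\sup\{\mu:\Prob(h_t(Q,0)\le\mu)\text{ is negligible}\},\\
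H_+(p)&=\inf\{\mu:\Prob(h_t(p,0)\ge\mu)\to0\},& b(p)&=\inf\{\mu:\Prob(h_t(p,0)\ge\mu)\text{ is negligible}\}.
\end{align*}
These functions are locally Lipschitz, $a(p)\le a(Q)$ for $p\in Q$, and
\[
\inf_{x,\w}H(p,x,\w)\le a(p)\le H_-(p)\le H_+(p)\le b(p).
\]
Our goal is $a=b$. The convex subsets of $B_K$ are totally bounded for $d_H$. So \eqref{eq:reg}, stationarity and a union bound over a net in each dyadic range of $t$ give the following. For each $K$ and $\e>0$ there are $C,\theta_0>0$ such that for $s,M\ge1$,
\begin{equation}\label{eq:net}
\Prob\bigl(h_t(Q,x)\le a(Q)-\e\text{ for some }Q\subset B_K,\ t\ge s,\ |x|\le Mt\bigr)\le CM^ds^{-\theta_0}.
\end{equation}
The same holds for the events $h_t(p,x)\ge b(p)+\e$.

The \emph{dual} semigroup $g\mapsto-S_t(-g)$ has all the properties of $S_t$ listed above. Passing to it replaces $a(p)$, $H_\pm(p)$ and $b(p)$ by $-b(-p)$, $-H_\mp(-p)$ and $-a(-p)$. Each statement below therefore has a dual version.

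\begin{lemma}\label{lem:limit}
Let $r_n\to\infty$, $\w_n\in\Omega$, $x_n\in\R^d$, and let $g_n$ be uniformly Lipschitz. Suppose that, in the media $\w_n$, $r_n^{-1}S_{r_nt}g_n(x_n+r_nx)\to U(x,t)$ locally uniformly, and
\[
\liminf_n h_{r_nt}(p,x_n+r_nx)\ge a(p)\qquad\forall\,p,x\in\R^d,\ t>0.
\]
Then $\partial_tU+a(DU)\le0$ in the viscosity sense.
\end{lemma}

\noindent\textbf{Step 3. Rare deviations come from traps.}
When $h_t(Q,x)$ is low for a set $Q$ with interior, the medium near $x$ holds down $h_t(p,x)$ for all $p\in Q$ at once. We think of this as a trap. The main step says that a lower bound which is very likely at one large scale can only be lost through traps.

\begin{prop}\label{prop:trap}
Let $\cK\subset\R^d$ be compact. Suppose that
\[
\liminf_{t\to\infty}\ \sup_{p\in\cK}\Prob(h_t(p,0)\le\mu)=0\qquad\text{and}\qquad\min_\cK a<\mu.
\]
Then there is a compact convex $Q$ with $a(Q)<\mu$, $Q\cap\cK\ne\emptyset$ and $\partial Q\cap\cK=\emptyset$.
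\end{prop}

\noindent\textbf{Step 4. Flatness and persistence.}
Where $a$ has a nonzero gradient, information travels at a nonzero speed and must pass through typical parts of the medium. With Step 3, this gives the next statement.

\begin{prop}\label{prop:flat}
The function $a$ is locally constant on $\{p:a(p)<H_+(p)\}$. Dually, $b$ is locally constant on $\{p:H_-(p)<b(p)\}$.
\end{prop}

Far from its center, a trap uses only the slopes in $\partial Q$. If those are reliable, the trap acts at all larger scales.

\begin{prop}\label{prop:persist}
For compact convex $Q$ and $p\in Q$, $H_+(p)\le\max\{a(Q),\max_{\partial Q}b\}$.
\end{prop}

\noindent\textbf{Step 5. The outermost gap.}
By Steps 3 and 4, a gap between $a$ and $b$ has to be surrounded by another such gap. Coercivity provides an outermost one, and this is a contradiction.

\subsection{The Counterexample}
At the scale $n_j=2^{2^j}$, the envelope leaves room for a field of variance about $\kappa(n_j)$ that is nearly constant on thin slabs. By choosing the best of polynomially many slabs, a player gains about $\sqrt{\kappa(n_j)\log n_j}$. The slabs can be nested, so the gains add. Their sum diverges exactly when \eqref{eq:test} fails. We hand long blocks of scales to the two players in turn.

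\section{Proof of Homogenization and the Variational Formula}
\subsection{Step 1: Decoupling}
\begin{proof}[Proof of Proposition~\ref{prop:dec}]
(a) The variable $X_z$ is a function of $(\xi_y)_{|y-z|\le r+R_0}$ and is $C$-Lipschitz for the maximum norm. For large $r$, these blocks of sites are at least $r$ apart. By uniform approximation we may compute as if Lipschitz functions of the blocks were smooth. Then $\sum_y|\partial_{\xi_y}X_z|\le C$.

Let $\chi$ be piecewise linear, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\e,\infty)$. For a centered Gaussian vector $\xi$ with covariance $\Sigma$ and an independent copy $\xi'$,
\[
\operatorname{Cov}(F(\xi),G(\xi))=\int_0^1\E\bigl[\nabla F(\xi)\cdot\Sigma\,\nabla G(s\xi+\sqrt{1-s^2}\,\xi')\bigr]\,ds.
\]
So the covariance of one $\chi(X_z)$ with a product of others is at most $Cm\kappa(r)/\e^2$. As $\kappa(r)\to0$, (D1) follows by induction on $m$.

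For (D2), take $\theta=1$, $m=\lceil N^c\rceil\le|Z|$ and $\delta=\sqrt{\tilde\kappa(N)\log N}$. Let $T$ be the largest average of $\min\{(\delta-X_z)_+,\delta\}$ over an $m$-element subset of $Z$. The gradient of any one such average has $\ell^1$ norm at most $C/m$ on each of $m$ blocks. As a function of a standard Gaussian vector that generates these blocks, the average therefore has squared Lipschitz constant at most $C(\kappa(0)/m+\kappa(r))$. The same is true of the maximum $T$. The hypothesis of (D2) gives $\E T\le N^d\delta N^{-3d}\le\delta/2$. Gaussian concentration~\cite[Theorem 5.6]{BLM} yields
\[
\Prob(T\ge\delta)\le\exp\Bigl(-\frac{\delta^2}{C(N^{-c}+\kappa(N))}\Bigr).
\]
This proves (D2), with $\tilde\kappa(N)$ a large multiple of $N^{-c}+\kappa(N)$.

(b) Property (D1) is immediate. For events $E,E'$ that depend on bounded sets at distance at least $r$, we have Bradley's inequality~\cite{B}
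\begin{equation}\label{eq:bradley}
\Prob(E\cap E')\le\Prob(E)\Prob(E')+2\pi\alpha^*(r)\sqrt{\Prob(E)\Prob(E')}.
\end{equation}
We recall the reason. Let $\rho$ be the correlation of the two indicators. Sum each centered indicator over $n$ translates, whose spacing is sent to infinity so that they become independent. The events that the two sums are positive have covariance at most $\alpha^*(r)$. By the central limit theorem, this covariance tends to $(2\pi)^{-1}\arcsin\rho$ as $n\to\infty$.

Take $\theta=1$, $\tilde\kappa(N)=1/N$, and let $q(m)=\Prob(\#\{z\in Z:X_z\le0\}\ge m)$. Then $q(1)\le N^{-2d}$. Split $Z$ in two by fair coin tosses. Given $4m$ points, each part receives at least $m$ of them with probability at least $1/2$. Hence \eqref{eq:bradley} gives $q(4m)\le2q(m)^2+4\pi\alpha^*(r)q(m)$, and for large $N\le r$,
\[
q(N^c)\le\bigl(2N^{-2d}+4\pi\alpha^*(N)\bigr)^{\lfloor c\log_4N\rfloor}\le N^{-3d-1}.
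\]

(c) Again (D1) is immediate. Take $\tilde\kappa(N)=1/N$. The probability that two of the $X_z$ are nonpositive is at most $N^{2d}(N^{-6d}+Cr^{-\beta})$. This gives (D2) with $\theta=\beta/(6d)$.
\end{proof}

\subsection{Step 2: Limits of solutions}
\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Compare the solution with an affine function of slope $p$ by \eqref{eq:comp}, and pass to the limit. For $0<\tau<t$ we get
\[
U(x,t)-p\cdot x+\tau a(p)\le\max_{B(x,C\tau)}\bigl(U(\cdot,t-\tau)-\ell_p\bigr).
\]
If a $C^1$ function $\varphi$ touches $U$ from above at $(x,t)$ and $p=D\varphi(x,t)$, the right-hand side is at most $U(x,t)-p\cdot x-\tau\partial_t\varphi(x,t)+o(\tau)$. Let $\tau\to0$.
\end{proof}

\subsection{Step 3: Traps}
We begin with a deterministic statement about Lipschitz functions. Fix $K$, $\delta\in(0,1]$ and $p_1,\dots,p_m\in\R^d$. Let $\cQ$ be the family of compact convex $Q\subset B_K$ that contain some $p_i$ and satisfy $\dist(p_i,\partial Q)\ge\delta/4$ for every $i$. The \emph{ascent rate} of a function $u$ at scale $R$ is
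\[
A_R(x)=\min_i\ R^{-1}\max_{|y|\le R}\bigl(u(x+y)-u(x)-p_i\cdot y\bigr).
\]
A unit cube is a set $z+[0,1]^d$ with $z\in\Z^d$.

\begin{lemma}\label{lem:geom}
There is $c>0$ such that the following holds for all large $N$. If $u$ is $K$-Lipschitz, $\varrho\in[\delta/2,\delta]$ and $A_N(x_0)\le\varrho-N^{-1/4}$, then either
\begin{enumerate}
\item[(i)] the set $Z=\{x\in B(x_0,2N):A_1(x)\le\varrho\}$ meets at least $N^c$ unit cubes, or
\item[(ii)] there are $x\in B(x_0,2N)$, $R\in[1,N]$ and $Q\in\cQ$ such that
\[
u(x+y)-u(x)\le\psi_Q(y)+\delta R\qquad\text{for }|y|\le R.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $c\to0$, in which $N$ is as large as we please in terms of $c$. Constants $C$ below depend only on $d$. Put $f_i=u-\ell_{p_i}$. Call $B(x,R)$ a \emph{summit} if $R\ge1$ and some $f_i$ attains its maximum over this ball at $x$. The center of a summit has $A_1=0$.

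\emph{Climbing.} Fix $i$ and a ball $B(x,T)\subset B(x_0,2N)$. For a unit cube $I$, let $x_I$ maximize $f_i$ on $I$. Let $r_I\in[1,\infty]$ be the supremum of the $R\ge1$ for which $x_I$ maximizes $f_i$ on $B(x_I,R)$, with $r_I=1$ if there is none. Build a path from $x$ as follows.
\begin{itemize}
\item From a point outside $Z$, move a distance at most $1$ and increase $f_i$ by at least $\varrho$. Charge $1$ for this move.
\item From a point of $Z$ lying in the cube $I$, jump to a point of $B(x_I,2r_I)$ where $f_i>f_i(x_I)$. Charge $(2+\sqrt d)r_I$.
\end{itemize}
Stop just before the total charge would exceed $T$. The path stays in $B(x,T)$, and it uses no cube twice because $f_i$ increases. Hence
\begin{equation}\label{eq:climb}
\max_{B(x,T)}f_i-f_i(x)\ge\varrho\Bigl(T-1-(2+\sqrt d)\sum_Ir_I\Bigr),
\end{equation}
where the sum is over the cubes used, including one at which the path may have stopped. If $I$ is used before $I'$ and $r_I>1$, then $f_i(x_{I'})>f_i(x_I)$, and so
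\begin{equation}\label{eq:sep}
|x_{I'}-x_I|\ge r_I.
\end{equation}

\emph{An isolated summit.} Apply \eqref{eq:climb} to $B(x_0,N)$ and the index that attains $A_N(x_0)$. This gives $\sum r_I\ge N^{3/4}/C$. There are fewer than $N^c$ terms, since (i) fails. So $B(x_0,2N)$ contains a summit $B'$ of radius $\sqrt N$.

Let $n(B)$ be the number of unit cubes that meet $Z\cap B$. Among the summits $B(x,R)\subset B'$, choose $B_*=B(x_*,R_*)$ so that $n(B(x,R))/R^{4c}$ is within a factor $3/2$ of its infimum. Since $n(B_*)\ge1$, comparison with $B'$ gives $R_*^{4c}\ge\frac23N^c$. Thus $R_*$ is as large as we please in terms of $c$. Every summit of radius $\rho$ inside $B_*$ has $n\ge\frac23n(B_*)(\rho/R_*)^{4c}$. Therefore a family of such summits at mutual distances greater than $\sqrt d$ has at most
\begin{equation}\label{eq:count}
\tfrac32(R_*/\rho)^{4c}
\end{equation}
members. Comparison with $B(x_*,1)$ also gives $n(B_*)\le CR_*^{4c}$.

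Define $M$ by $M^{4c}=5/4$, and let $\rho_0=R_*/M$. Then $M\to\infty$, and we may assume $\rho_0\ge\sqrt d$. For $\rho=\rho_0$ the bound \eqref{eq:count} is less than $2$, and $B(x_*,\rho_0)$ is a summit. So no summit of radius $\rho_0$ is centered in the annulus
\[
\mathcal A=\{x:3\rho_0<|x-x_*|\le R_*/2\}.
\]
Suppose that $B(x,T+\sqrt d)\subset\mathcal A$. Then all $r_I$ in \eqref{eq:climb} are at most $\rho_0$. By \eqref{eq:sep} and \eqref{eq:count}, at most $C(R_*/\rho)^{4c}$ of them lie in $(\rho,2\rho]$, for $1\le\rho\le\rho_0$. At most $n(B_*)$ of them equal $1$. Summing over dyadic $\rho$, with $4c\le1/2$, gives $\sum r_I\le C\rho_0$. Thus, for every $i$,
\begin{equation}\label{eq:climb2}
\max_{B(x,T)}f_i-f_i(x)\ge\tfrac12\delta T-C\rho_0.
\end{equation}

\emph{The cone.} Let $R=\rho_0\sqrt M=R_*/\sqrt M$. Along a subsequence, $(u(x_*+Ry)-u(x_*))/R$ converges locally uniformly to a $K$-Lipschitz $\tilde u$ with $\tilde u(0)=0$. The set $Q=\{q:\tilde u\le\ell_q\}$ is closed, convex and contained in $B_K$. It contains some $p_i$, because $B_*$ is a summit. By \eqref{eq:climb2}, for all $i$ and $y\ne0$,
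\[
\max_{B(y,|y|/2)}(\tilde u-\ell_{p_i})-(\tilde u-\ell_{p_i})(y)\ge\delta|y|/4.
\]
If $q\in Q$ and $|q-p_i|<\delta/4$, it follows that $0\ge(\tilde u-\ell_q)(y)+\delta|y|/8$ for all $y$. Then $q$ is interior to $Q$. Hence $Q\in\cQ$. Since $\tilde u\le\psi_Q$, (ii) holds far along the subsequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trap}]
Choose $p_1\in\cK$ with $a(p_1)=\mu-5\e$, $\e>0$. Take $K\ge\Lambda(|p_1|)$ with $\cK\subset B_K$. Put $\Lambda=\Lambda(K)$ and $\delta=\min(1,\e/\Lambda)$. Choose $p_2,\dots,p_m\in\cK$ so that the open balls of radius $\delta/4$ about the $p_i$ cover $\cK$. Every $Q\in\cQ$ then meets $\cK$, and its boundary does not. So we assume that $a(Q)\ge\mu$ for all $Q\in\cQ$, and derive the contradiction $a(p_1)\ge\mu-4\e$.

\emph{Scales.} Take $c$ from Lemma~\ref{lem:geom}, $\theta_0$ from \eqref{eq:net}, and $\theta,\tilde\kappa$ from (D2) for $\Lambda$-observables and the exponent $c/2$. Decrease $\theta$ so that $\theta\le1/(6d)$ and $\theta\le\theta_0/(4d+1)$. For integers $N_0$ and $s_0\ge N_0^{1/\theta}$, set $\varrho_0=\delta$, $\mu_0=\mu-\e$, and
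\begin{align*}
N_{k+1}&=\lfloor N_k^{1+\theta}\rfloor,& s_{k+1}&=N_ks_k,\\
\varrho_{k+1}&=\varrho_k-N_k^{-1/4},& \mu_{k+1}&=\mu_k-\sqrt{\tilde\kappa(N_k)\log N_k}.
\end{align*}
By induction, $N_k\le s_k^\theta$. The numbers $y_k=\sqrt{\log N_k}$ grow geometrically, so
\[
\sum_k\sqrt{\tilde\kappa(N_k)\log N_k}\le C_\theta\int_{y_0/2}^\infty\sqrt{\tilde\kappa(e^{y^2})}\,dy.
\]
This is where the integral test enters. For large $N_0$ we have $\varrho_k\ge\delta/2$ and $\mu_k\ge\mu-2\e$ for all $k$.

\emph{Renormalization.} Let $D=4\sqrt d$, and define
\begin{align*}
X^0&=\min\{h_{s_0/\Lambda}(p_i,x):i\le m,\ x\in[0,s_0]^d\},\\
Y^{k+1}&=\inf\{h_{R/\Lambda}(Q,x):Q\in\cQ,\ s_k\le R\le s_{k+1},\ |x|\le Ds_{k+1}\}.
\end{align*}
Let $X^{k+1}$ be the minimum of $Y^{k+1}$ and the $\lceil N_k^c\rceil$-th smallest of the numbers $X^k_z$, $z\in s_k\Z^d\cap B_{Ds_{k+1}}$. Then $X^k$ is a $\Lambda$-observable of radius $2Ds_k$. We claim that $N_0$ and $s_0$ can be chosen so that
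\begin{equation}\label{eq:ren}
\Prob(X^k\le\mu_k)\le N_k^{-3d}\qquad\forall\,k.
\end{equation}
Assume this for $k$. Divide the points $z$ into a bounded number of $2Ds_k$-sparse sets, each of size at most $N_k^d$. If $N_k^c$ of the $X^k_z$ are at most $\mu_{k+1}$, one of these sets contains $N_k^{c/2}$ of them. By (D2) for $X^k-\mu_{k+1}$, and \eqref{eq:net} for $Y^{k+1}$,
\[
\Prob(X^{k+1}\le\mu_{k+1})\le CN_k^{-3d-1}+CN_k^ds_k^{-\theta_0}\le CN_k^{-3d-1}\le N_{k+1}^{-3d},
\]
provided $N_0$ is large, independently of $s_0$. Fix such an $N_0$. By the hypothesis, \eqref{eq:reg} and a finite union bound, $\Prob(X^0\le\mu-\e)\to0$ along a sequence of $s_0$. So we can fix $s_0$ to start the induction.

\emph{A subsolution.} Let $L$ be large and suppose that $h_L(p_1,0)\le\mu-4\e$. Define the $K$-Lipschitz function
\[
u(x)=\max_{0\le t\le L}\bigl\{S_t\ell_{p_1}(x)+(\mu-3\e)t\bigr\},
\]
and let $f=u-\ell_{p_1}$. Then $0\le f\le CL$ and $f(0)\ge\e L$. Let $x_0$ maximize $f(x)-\delta|x|/2$. We have $|x_0|\le CL$, $f(x_0)\ge\e L$, and $A_R(x_0)\le\delta/2$ for all $R$.

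By \eqref{eq:lip} there is $\lambda>0$, independent of $L$, such that for $x\in B(x_0,\lambda L)$ the maximum defining $u(x)$ is attained at a time $t\ge\lambda L$. Bounding $u$ below by the term with time $t-\tau$ gives $S_\tau u(x)\ge u(x)-(\mu-3\e)\tau$ for $\tau\le\lambda L$. Take $\tau=R/\Lambda$ and use \eqref{eq:comp}. For such $x$, $R\le\lambda L$ and $Q\subset B_K$, we obtain
\begin{equation}\label{eq:touch}
u(x+\cdot)-u(x)\le\psi_Q+\delta R\ \text{ on }B_R\quad\Longrightarrow\quad h_{R/\Lambda}(Q,x)\le\mu-2\e.
\end{equation}
It follows that whenever $z\in s_k\Z^d$, $x\in z+[0,s_k]^d$ and $B(x,4s_k)\subset B(x_0,\lambda L)$,
\begin{equation}\label{eq:cascade}
A_{s_k}(x)\le\varrho_k\quad\Longrightarrow\quad X^k_z\le\mu-2\e.
\end{equation}
For $k=0$, this is \eqref{eq:touch} with $Q=\{p_i\}$. To pass from $k$ to $k+1$, apply Lemma~\ref{lem:geom} to $u(s_k\,\cdot)/s_k$ with $N=N_k$ and $\varrho=\varrho_k$. In case (i) the induction hypothesis bounds the order statistic. In case (ii), \eqref{eq:touch} bounds $Y^{k+1}_z$.

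Finally, let $k$ be the largest index with $4s_k\le\lambda L$, so that $L\le CN_ks_k$. Apply \eqref{eq:cascade} at $x_0$. There are at most $CN_k^d$ possible values of $z$, so \eqref{eq:ren} gives
\[
\Prob(h_L(p_1,0)\le\mu-4\e)\le CN_k^{-2d}.
\]
Since $\log N_k$ grows geometrically, $\log L\le C\log N_k$. The probability is therefore negligible, and $a(p_1)\ge\mu-4\e$.
\end{proof}

\subsection{Step 4: Flatness and persistence}
\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Since $a$ is locally Lipschitz and $\{a<H_+\}$ is open, it is enough to rule out a point $q$ of differentiability with $v=Da(q)\ne0$ and $\mu=a(q)<H_+(q)$. We will show that such a point has, for some $\gamma'>0$,
\begin{equation}\label{eq:amp}
\liminf_{T\to\infty}\Prob(h_T(q,0)<\mu+\gamma')=0.
\end{equation}
Then Proposition~\ref{prop:trap} applies to a small ball $\cK$ about $q$; here $\min_\cK a<\mu$ because $v\ne0$. The set $Q$ it provides contains $\cK$, because $\cK$ is connected. So $a(q)\le a(Q)<\mu$, a contradiction. To prove \eqref{eq:amp}, put $\Lambda=\Lambda(\Lambda(|q|+1))$.

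\emph{Straight paths.} We first show that for each $\eta>0$ there are $\gamma>0$ and an unbounded set of integers $s$ with
\begin{equation}\label{eq:amp1}
\Prob\Bigl(\min_{x\in[0,s]^d}h_s(q,x)\le\mu+\gamma\Bigr)\le\eta.
\end{equation}
Since $H_+(q)>\mu$, there is $c>0$ such that $\Prob(h_r(q,0)\ge\mu+4c)\ge c$ along a sequence of integers $r\to\infty$. For an integer $N$, let $E_r$ be the event that each $x\in[0,Nr]^d$ admits $\tau\in[0,N-1]$ with $h_r(q,x-\tau rv)\ge\mu+c$. By \eqref{eq:reg}, $E_r$ holds if, for each $x$ in a net of $CN^d$ points, $h_r(q,\cdot)>\mu+2c$ at the lattice point nearest to $x-\tau rv$ for some $\tau\in[0,N-1]$. Let $\tau$ range over the multiples of $5\Lambda/|v|$, and use (D1). Along our sequence,
\[
\limsup_r\Prob(E_r^c)\le CN^d(1-c)^{(N-1)|v|/(5\Lambda)}.
\]
Fix $N$ so that this is less than $\eta$. Let $E_r'(\gamma)$ be the event that $h_t(p,x)\ge a(p)-\gamma$ whenever $|p|\le1/\gamma$, $t\ge\gamma r$ and $|x|\le r/\gamma$. Its probability tends to $1$ by \eqref{eq:net}. So \eqref{eq:amp1}, with $s=Nr$, follows if for some $\gamma>0$ and all $r\ge1/\gamma$, the event $E_r\cap E'_r(\gamma)$ forces $h_{Nr}(q,\cdot)>\mu+\gamma$ on $[0,Nr]^d$.

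Suppose this fails for $\gamma_n\to0$, at scales $r_n$, points $x_n$ and media $\w_n$. Along a subsequence, $t\,(\mu-h_{r_nt}(q,x_n+r_nx))$ converges locally uniformly to a Lipschitz function $F(x,t)\le0$ with $F(0,N)=0$. By Lemma~\ref{lem:limit},
\[
\partial_tF+a(q+DF)-\mu\le0.
\]
The events $E_{r_n}$ give $\tau\in[0,N-1]$ with $F(-\tau v,1)\le-c$. Put $t_0=N-\tau$. By \eqref{eq:comp},
\[
F(-\tau v,t_0)\le F(-\tau v,1)+\sup F(\cdot,t_0-1)\le-c.
\]
Take a smooth $\chi\colon\R^d\to[0,1]$ with $\chi(0)=1$ and with support so small that $F(x,t_0)\le-\frac c2\chi(x+\tau v)$. For $0<\lambda\le c/2$, let $e(\lambda)$ be the maximum of $|a(q+p)-\mu-v\cdot p|$ over $|p|\le\lambda\|D\chi\|_\infty$. Then $e(\lambda)=o(\lambda)$, and
\[
-\lambda\chi(x+(N-t)v)+e(\lambda)(t-t_0)
\]
is a classical supersolution that lies above $F$ at time $t_0$. Comparison gives $F(0,N)\le-\lambda+Ne(\lambda)<0$ for small $\lambda$. This contradiction proves \eqref{eq:amp1}.

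\emph{General paths.} The margin $\gamma$ depends on $\eta$. We now fix one small $\eta$, depending only on $d$, $\Lambda$ and $|v|$, and improve the probability with a fixed margin. Let $q'=q+\delta v/|v|$. Take $\delta\in(0,1)$ so small that $a(q')>\mu+\delta|v|/2$ and $h_s(q',\cdot)\ge h_s(q,\cdot)-\gamma/4$. Let $M$ be a large integer and $T=Ms$. By \eqref{eq:comp},
\[
S_{t+s}\ell_q(x)-q'\cdot x\le-s\,h_s(q',x)+\max_{B(x,\Lambda s)}(S_t\ell_q-\ell_{q'}).
\]
Iterating, we find $x_0=0,x_1,\dots,x_M$ with $|x_{i+1}-x_i|\le\Lambda s$ and
\begin{equation}\label{eq:path}
h_T(q,0)\ge\frac1M\sum_{i<M}h_s(q',x_i)-\frac{\delta|x_M|}T.
\end{equation}
By \eqref{eq:net}, with probability tending to $1$ as $s\to\infty$, every term of the sum is at least $\mu+\delta|v|/2$. If $|x_M|\le|v|T/4$, we then get $h_T(q,0)\ge\mu+\delta|v|/4$.

Suppose instead that $|x_M|>|v|T/4$. Call a cube of the grid $s\Z^d$ bad if $h_s(q,\cdot)\le\mu+\gamma/2$ somewhere in it. Consider the first exits of the path from concentric balls. They give $2m$ points $x_i$, $i<M$, whose cubes have $(\Lambda+\sqrt d)s$-sparse corners, where $m=\lceil\beta M\rceil$ and $\beta=\beta(d,\Lambda,|v|)>0$. There are at most $C_1^M$ ways to choose the cubes of a path and a subset of them, with $C_1=C_1(d,\Lambda)$. Choose $\eta$ so that $C_1\eta^\beta\le1/2$. By \eqref{eq:amp1} and (D1), the probability that some path has $m$ sparse bad cubes is at most $2^{-M}+o(1)$, as $s\to\infty$ in \eqref{eq:amp1}. Outside this event, $m$ terms in \eqref{eq:path} are at least $\mu+\gamma/4$. Hence
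\[
h_T(q,0)\ge\mu+\beta\gamma/4-\delta\Lambda\ge\mu+\delta|v|/4
\]
if $\delta$ is small, independently of $M$. Let $s\to\infty$ and then $M\to\infty$ to get \eqref{eq:amp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
Average the rotations of $\psi_Q$ against a smooth density concentrated near the identity of $SO(d)$. The result is a function $\psi_{Q'}$ that is smooth off the origin. The set $Q'$ is close to $Q$, and each point of $\partial Q'$ lies within $d_H(Q,Q')$ of $\partial Q$. By continuity, we may therefore assume that $\psi=\psi_Q$ is smooth off the origin. Let $Q\subset B_K$ and $\Lambda=\Lambda(\Lambda(K))$.

Fix $\nu>\max\{a(Q),\max_{\partial Q}b\}$ and $0<\del\le1/(2\Lambda)$. For $x\ne0$ we have $D\psi(x)\in\partial Q$. Consider the two events
\[
h_R(Q,0)\le\nu,\qquad\qquad h_{\delta|x|}(D\psi(x),x)\le\nu\quad\forall\,|x|>\delta R.
\]
The first has nonnegligible probability as a function of $R$. The second fails with negligible probability, by \eqref{eq:net} for $b$. So for some $R$ they occur together with positive probability. Work on their intersection, and put $\rho(x)=R$ if $|x|\le\delta R$ and $\rho(x)=\delta|x|$ otherwise. Then
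\begin{equation}\label{eq:cone}
S_{\rho(x)}\psi(x)\ge\psi(x)-(\nu+C\delta)\rho(x)\qquad\forall\,x,
\end{equation}
with $C$ independent of $\delta$. For $|x|\le\delta R$, this follows from the first event and \eqref{eq:lip}. For other $x$ it follows from the second event and \eqref{eq:comp}: since $|D^2\psi(y)|\le C/|y|$, $\psi$ is within $C\delta\rho(x)$ of its tangent plane on $B(x,\Lambda\rho(x))$.

By \eqref{eq:comp} and \eqref{eq:cone}, for $t\ge\rho(x)$,
\[
(S_t\psi-\psi)(x)\ge-(\nu+C\delta)\rho(x)+\min_{B(x,\Lambda\rho(x))}(S_{t-\rho(x)}\psi-\psi).
\]
Iterate this from $(x,t)=(0,T)$, moving each time to a minimizing point, until the remaining time is less than $\rho(x)$. The points stay in $B_{\Lambda T}$, so that time is at most $R+\delta\Lambda T$. With \eqref{eq:lip} we get $h_T(Q,0)\le\nu+C\delta+CR/T$. Thus $\limsup_Th_T(p,0)\le\nu+C\delta$ with positive probability. This upper limit is translation invariant by \eqref{eq:reg}, so the bound holds almost surely. Hence $H_+(p)\le\nu+C\delta$. Let $\delta\to0$, and then decrease $\nu$.
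\end{proof}

\subsection{Step 5: The outermost gap}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $a<b$ somewhere. The level sets of $a$ or $b$ have nonempty interior for only countably many levels. Choose $\mu_1<\mu_2$ outside this countable set so that
\[
\Gamma=\{a<\mu_1,\ b>\mu_2\}
\]
is nonempty. It is open, and it is bounded by coercivity. Its boundary lies in the union of the compact sets
\[
\Sigma_1=\{a=\mu_1,\ b\ge\mu_2\},\qquad\Sigma_2=\{a\le\mu_1,\ b=\mu_2\}.
\]
By Proposition~\ref{prop:flat}, $H_-=H_+=\mu_i$ on $\Sigma_i$. So these sets are disjoint, and $a<\mu_1$ on $\Sigma_2$. Let $p_*$ be a point of largest norm in $\Sigma_1\cup\Sigma_2$. By duality we may assume $p_*\in\Sigma_2$.

Let $\cW$ be the union of all bounded open sets $W$ with $\partial W\subset\Gamma$. Then
\[
\Gamma\subset\cW\subset\{|p|<|p_*|\}.
\]
So the compact set $\cK=\Sigma_2\setminus\cW$ contains $p_*$. On $\cK$ we have $a<\mu_1<H_-$. Proposition~\ref{prop:trap} gives a compact convex $Q$ with $a(Q)<\mu_1$, $Q\cap\cK\ne\emptyset$ and $\partial Q\cap\cK=\emptyset$. In particular $Q$ has interior, and $\partial Q$ is connected because $d\ge2$.

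We claim that $\partial Q\subset\cW$. Since $a<\mu_1$ on $Q$, a point $q\in\partial Q$ with $b(q)\ge\mu_2$ lies in $\Gamma$ or in $\Sigma_2\setminus\cK$, and hence in $\cW$. Such a point exists by Proposition~\ref{prop:persist}, because $H_+=\mu_2$ on $Q\cap\cK$. Next, let $q\in\partial Q\cap\overline\cW$ have $b(q)<\mu_2$. A small ball about $q$ misses $\Gamma$ and meets one of the sets $W$. It misses $\partial W$, so it lies in $W$. Thus $\partial Q\cap\cW$ is nonempty, open and closed in $\partial Q$, which proves the claim.

Cover $\partial Q$ by finitely many of the sets $W$. Their union with $Q$ is bounded and open, and its boundary lies in $\Gamma$. Hence $Q\subset\cW$, contradicting $Q\cap\cK\ne\emptyset$.

So $a=b$; call this function $\Hb$. Letting $s\to\infty$ in \eqref{eq:net} and in its version for $b$, we find that almost surely, for every $M$,
\begin{equation}\label{eq:as}
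\lim_{t\to\infty}\ \sup_{|p|\le M,\ |x|\le Mt}|h_t(p,x)-\Hb(p)|=0.
\end{equation}
For Lipschitz $g$, the functions $u^\e(x,t)=\e S_{t/\e}[\e^{-1}g(\e\,\cdot)](x/\e)$ are uniformly Lipschitz. On the event \eqref{eq:as}, Lemma~\ref{lem:limit} and its dual show that every subsequential limit solves \eqref{eq:hjbar}. That solution is unique. Uniformly continuous data follow by approximation, since both equations are contractions in the supremum norm.
\end{proof}

\subsection{The Variational Formula}
\begin{proof}[Proof of Corollary~\ref{cor:formula}]
By duality, it suffices to prove the first equality. Let $\phi\in\mathcal S$ have $\mathcal H^+(\phi,p,\w)\le\mu$ almost surely. Comparison gives $S_t(\ell_p+\phi)\ge\ell_p+\phi-\mu t$. By the ergodic theorem for mean-zero increments (see~\cite[\S5.1]{K}), $\phi(x)=o(|x|)$ almost surely. So \eqref{eq:comp} gives $h_t(p,0)\le\mu+o(1)$, and $\Hb(p)\le\mu$.

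Conversely, take $\Hb(p)<\mu'<\mu$ and $\delta\in(0,1)$. With $\sup\emptyset=0$, let
\[
T(x)=1+\sup\{(t-\delta|x-y|)_+:\ t>0,\ y\in\R^d,\ h_t(p,y)>\mu'\}.
\]
By \eqref{eq:as}, $T$ is almost surely finite. It is stationary and $\delta$-Lipschitz, and $h_{T(x)}(p,x)\le\mu'$. With $C_0=\Lambda(|p|)+|\mu|+1$, put
\[
u(x)=\max_{t\ge0}\bigl\{S_t\ell_p(x)+\mu t-C_0(t-T(x))_+\bigr\}.
\]
This function is Lipschitz, uniformly in $\w$ and $\delta$. The choice $t=T(x)$ does strictly better than $t=0$, so the maximum is attained at some $t_0>0$. For $\tau<t_0$ and all $y$,
\[
u(y)\ge S_{t_0-\tau}\ell_p(y)+\mu(t_0-\tau)-C_0(t_0-T(x))_+-C_0\delta|y-x|.
\]
By \eqref{eq:comp}, $S_\tau u(x)\ge u(x)-(\mu+C\delta)\tau$. On the other hand, if a smooth $\varphi$ touches $u$ from above at $x$, then $S_\tau u(x)\le u(x)-\tau H(D\varphi(x),x,\w)+o(\tau)$. So $\phi=u-\ell_p$ satisfies $\mathcal H^+(\phi,p,\w)\le\mu+C\delta$. Finally, $\phi$ is stationary. Its bounded truncations have mean-zero increments, and hence so does $\phi$, by dominated convergence. Thus $\phi\in\mathcal S$.
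\end{proof}

\section{Proof of Sharpness}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We may assume $\kappa(r)\to0$; otherwise replace $\kappa$ by its minimum with $1/\log(2+r)$.

\emph{The field.} Let $n_j=2^{2^j}$, $\kappa_j=\kappa(n_{j+4})$ and $\sigma_j^2=\min(\kappa_j-\kappa_{j+1},2^{-j})$. Since $\kappa$ is monotone, the failure of \eqref{eq:test} gives $\sum2^{j/2}\sqrt{\kappa_j}=\infty$. As $\sqrt{\kappa_j}\le\sum_{l\ge j}\sqrt{\kappa_l-\kappa_{l+1}}$, it follows that $\sum2^{j/2}\sigma_j=\infty$. Fix $j_*\ge1$ with $n_{j_*}\ge d$. Divide the integers $j\ge j_*$ into consecutive blocks $\{i,\dots,J\}$, each with
\begin{equation}\label{eq:block}
\sum_{j=i}^J\sigma_j\sqrt{\log n_j}\ge5n_i.
\end{equation}
Assign to the blocks the \emph{thin directions} $e_1$ and $e_2$ alternately.

Let $\Pi_j\subset\Z^d$ be a box with $n_j^5$ sites along the thin direction and $n_j^9$ along each other direction. Take independent standard Gaussians $\zeta^j_y$, and put
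\[
\xi^j_z=|\Pi_j|^{-1/2}\sum_{y\in z+\Pi_j}\zeta^j_y,\qquad\xi_z=\sum_{j\ge j_*}\sigma_j\xi^j_z.
\]
The covariance of $\xi^j$ lies in $[0,1]$ and vanishes at distances $n_j^{16}=n_{j+4}$ and beyond. So
\[
0\le\E[\xi_0\xi_z]\le\sum_{j:\,n_{j+4}>|z|}(\kappa_j-\kappa_{j+1})\le\kappa(|z|).
\]
In particular, $\xi$ is ergodic.

\emph{The game.} Write $[s]=\max(-1,\min(s,1))$. Let $G(x)$ be the multilinear interpolation of $[\xi_z]$. Let $D(v)$ be the distance from $v\in\R^d$ to the segment joining $-e_1$ and $e_1$. Set
\[
H(p,x,\xi)=\max_{|v|\le3}\{-p\cdot v-4D(v)\}-|p_2|-p_3-G(x).
\]
Then $H\ge|p|-13$, and $H$ is a Gaussian medium with envelope $\kappa$. Consider the game with dynamics and cost
\[
\dot x=v+we_2+e_3,\quad x(0)=0,\qquad\int_0^T\bigl(G(x)+4D(v)\bigr)\,dt.
\]
The minimizer chooses $|v(t)|\le3$, and the maximizer chooses $|w(t)|\le1$. The controls are separated, so by~\cite{ES} the upper and lower values, defined with nonanticipating strategies, both equal $(S_T0)(0)=Tu^{1/T}(0,1)$.

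Take a block $\{i,\dots,J\}$ with thin direction $e_2$, and let $T=n_J^8$. We show that, with probability tending to $1$ as $i\to\infty$, the maximizer can secure $T-o(T)$.

\emph{Good points.} Let $i\le j\le J$ and $n=n_j$. A \emph{$j$-slab} is a lattice box with half-width $n^4$ in the thin direction and $6n^8$ in the others. It is \emph{high} if $\xi^j\ge\frac12\sqrt{\log n}$ on it. The increments of $\xi^j$ within a slab have variance at most $C/n$. So the oscillation of $\xi^j$ there exceeds $1$ with probability at most $Ce^{-n/C}$. By asking that $\xi^j\ge\sqrt{\log n}$ at the center, we see that a slab is high with probability at least $n^{-2/3}$.

Call $z\in\Z^d$ \emph{$j$-good} if one of the slabs centered at $z+3kn^5e_2$, $1\le k\le n$, is high. These $n$ events are independent, so $z$ is $j$-good with probability at least $1-e^{-n^{1/3}}$. Tile space by \emph{$j$-cubes} of side $n^9$, and call one \emph{bad} if it contains a lattice point that is not $j$-good. An $i$-cube is also called bad if $|\sum_{l<i}\sigma_l\xi^l|>n_i$ somewhere in it; this sum has variance at most $1$. Each $j$-cube is bad with probability at most $e^{-n^{1/4}}$. The range of dependence is a bounded number of $j$-cubes.

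A trajectory has speed at most $5$. So the $j$-cubes within distance $n^9$ of it form a connected family that contains the cube at the origin and has at most $m_j=C\lceil T/n^9\rceil$ members. There are at most $C^{m_j}$ choices of such a family and a subfamily. Hence the probability that one of these families contains at least $n^{-1/5}m_j$ bad cubes is at most
\[
\exp\bigl(Cm_j-n^{1/20}m_j/C\bigr)\le1/n.
\]
We exclude these events for $i\le j\le J$. The field $\sum_{l>J}\sigma_l\xi^l$ has variance at most $2^{-J}$, and $\log T\le8\cdot2^J$. So we may also assume that its absolute value is at most $n_i$ on $B_{6T}$. The excluded probability tends to $0$.

Given a trajectory, take the bad $j$-cubes within distance $n_j^9$ of it, for $i\le j\le J$. Enlarge each by $n_j^9$, and project them to the third axis. Call the union $E\subset\R$. There are no such cubes for $j=J$, because $n_J^{-1/5}m_J<1$. For $j<J$ we have $T\ge n_j^9$. So, uniformly over trajectories,
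\[
|E|\le CT\sum_{j\ge i}n_j^{-1/5}=o(T).
\]

\emph{The strategy.} Divide $[0,T)$ into \emph{$j$-epochs} of length $n_j^8$; these partitions are nested. Set $y_{J+1}=0$. At the start of each $j$-epoch, treating larger $j$ first, the maximizer forms a lattice point $z$. Its second coordinate is $y_{j+1}$, and the others are the integer parts of those of the current state. He sets $y_j=y_{j+1}+3kn_j^5$, where $k$ indexes a high slab if $z$ is $j$-good, and $k=1$ otherwise. With the target $y(t)=y_i$, he plays $w=[y-x_2]$. This strategy is nonanticipating.

Suppose that at some time $|x_2-y|\le1$ and $x_3\notin E$. For each $j$, the current point $z$ is within distance $n_j^9$ of $x$, so it is $j$-good. We have $|y-y_j|\le6n_j^3$, and the state has moved at most $5n_j^8$ during the $j$-epoch. So the vertices of the unit cube containing $x$ lie in the chosen high slab, for every $j$. They also lie in no bad $i$-cube. By \eqref{eq:block}, $\xi\ge\frac52n_i-2n_i\ge1$ at these vertices. Hence $G(x)=1$.

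It remains to bound the other times. Let $\Delta=\int_0^TD(v)\,dt$, and note that $|v_2|,|v_3|\le D(v)$. The initial value of $y$ and its jumps add up to at most $\sum_{j\ge i}3n_j^6\,T/n_j^8=o(T)$. Between jumps, $|x_2-y|$ has derivative at most $D(v)-\mathbf 1_{\{|x_2-y|>1\}}$. So the time spent with $|x_2-y|>1$ is at most $\Delta+o(T)$. Since $\dot x_3\ge1-D(v)$,
\[
\int_0^T\mathbf 1_E(x_3)\,dt\le\int_0^T\mathbf 1_E(x_3)\,\dot x_3\,dt+\Delta\le|E|+\Delta.
\]
Whatever the minimizer does, the cost is therefore at least
\[
T-2\bigl(2\Delta+o(T)\bigr)+4\Delta=T-o(T).
\]

For a block with thin direction $e_1$, apply the same construction to $-\xi$, with the first coordinate in place of the second. The minimizer plays $v=[y-x_1]e_1$. Then $\Delta=0$, and the maximizer has no influence on $x_1$ or $x_3$. The cost is at most $-T+o(T)$.

The value always lies in $[-T,T]$. So $u^{1/T}(0,1)$ tends in probability to $1$ along blocks of the first kind, and to $-1$ along blocks of the second.
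\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and A. Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999).
\bibitem{AC} S. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{ACS} S. Armstrong, P. Cardaliaguet and P. Souganidis, Error estimates and convergence rates for the stochastic homogenization of Hamilton-Jacobi equations, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{AS} S. Armstrong and P. Souganidis, Stochastic homogenization of level-set convex Hamilton-Jacobi equations, \emph{Int. Math. Res. Not.} (2013).
\bibitem{ATY} S. Armstrong, H. Tran and Y. Yu, Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension, \emph{J. Differential Equations} 261 (2016).
\bibitem{BC} M. Bardi and I. Capuzzo-Dolcetta, \emph{Optimal Control and Viscosity Solutions of Hamilton-Jacobi-Bellman Equations}, Birkh\"auser, 1997.
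\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford Univ. Press, 2013.
\bibitem{B} R. Bradley, Equivalent mixing conditions for random fields, \emph{Ann. Probab.} 21 (1993).
\bibitem{DK} A. Davini and E. Kosygina, Homogenization of viscous and non-viscous HJ equations: a remark and an application, \emph{Calc. Var. Partial Differential Equations} 56 (2017).
\bibitem{DSZ} A. Davini, R. Saona and B. Ziliotto, Stochastic homogenization of HJ equations: a differential game approach, preprint (2024).
\bibitem{ES} L. C. Evans and P. Souganidis, Differential games and representation formulas for solutions of Hamilton-Jacobi-Isaacs equations, \emph{Indiana Univ. Math. J.} 33 (1984).
\bibitem{FFZ} W. Feldman, J.-B. Fermanian and B. Ziliotto, An example of failure of stochastic homogenization for viscous Hamilton-Jacobi equations without convexity, \emph{J. Differential Equations} 280 (2021).
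\bibitem{FS} W. Feldman and P. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations, \emph{J. Math. Pures Appl.} 108 (2017).
\bibitem{F} X. Fernique, Continuit\'e des processus Gaussiens, \emph{C. R. Acad. Sci. Paris} 258 (1964).
\bibitem{G} H. Gao, Random homogenization of coercive Hamilton-Jacobi equations in 1d, \emph{Calc. Var. Partial Differential Equations} 55 (2016).
\bibitem{GZ} G. Garnier and B. Ziliotto, Percolation games, \emph{Math. Oper. Res.} 48 (2023).
\bibitem{J} G. Jin, Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations, arXiv:2612.01450.
\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan, Stochastic homogenization of Hamilton-Jacobi-Bellman equations, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{K} A. Krishnan, Variational formula for the time-constant of first-passage percolation, \emph{Comm. Pure Appl. Math.} 69 (2016); arXiv:1311.0316.
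\bibitem{LS} P.-L. Lions and P. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, \emph{Comm. Partial Differential Equations} 30 (2005).
\bibitem{M} S. Muirhead, A sprinkled decoupling inequality for Gaussian processes and applications, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{RT} F. Rezakhanlou and J. Tarver, Homogenization for stochastic Hamilton-Jacobi equations, \emph{Arch. Ration. Mech. Anal.} 151 (2000).
\bibitem{S} P. Souganidis, Stochastic homogenization of Hamilton-Jacobi equations and some applications, \emph{Asymptot. Anal.} 20 (1999).
\bibitem{Sz} A.-S. Sznitman, Decoupling inequalities and interlacement percolation on $G\times\Z$, \emph{Invent. Math.} 187 (2012).
\bibitem{Z} B. Ziliotto, Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample, \emph{Comm. Pure Appl. Math.} 70 (2017); arXiv:1512.06375.
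\end{thebibliography}

\end{document}
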